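\documentclass[12pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,mathrsfs,esint}
\usepackage[hidelinks]{hyperref}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\B}{\mathbb B}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\hh}{\mathfrak h}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\dimH}{dim_{\mathcal H}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dv}{div}

\title[Singular sets of full dimension]{Singular Sets of Full Dimension\\ for Minima of Quasiconvex Integrals}
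\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Under the hypotheses of the partial regularity theorems of Evans and of Acerbi and Fusco, the singular set of a minimizer can have full Hausdorff dimension. It is always negligible for a logarithmic gauge. For strongly polyconvex integrands of quadratic growth its dimension is less than the ambient one, with no bound on second derivatives.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
{\small\tableofcontents}

\section{The results}

Evans \cite{Ev} proved that minimizers of strongly quasiconvex integrals are regular outside a closed set of measure zero. Acerbi and Fusco \cite{AF} then removed his growth condition on the second derivatives of the integrand. Giaquinta \cite{GiaICM,GiaETH} raised the problem of bounding the Hausdorff dimension of the singular set. Kristensen and Mingione \cite{KM} showed that it is less than the ambient dimension for Lipschitz minimizers. Recently De Filippis, Kristensen, Mingione and Strong \cite{DKMS} obtained the same conclusion for all minimizers, provided the integrand has a bounded ellipticity ratio. Neither of the two classical theorems makes this assumption.

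We show that in the generality of either theorem the problem has a negative answer: the singular set can have full dimension. An ellipticity ratio that grows arbitrarily slowly is enough for this. We also prove a substitute for the dimension bound which is valid in both classes, and we show that the phenomenon separates quasiconvexity from polyconvexity.

We consider
\begin{equation}\label{functional}
 \mathcal F[u;\Omega]=\int_\Omega F(Du)\dd x,\qquad u\colon\Omega\subset\R^n\to\R^N .
\end{equation}
For an exponent $p\ge2$ and constants $L,\lambda>0$, the hypotheses of \cite{AF} are
\begin{gather}
 F\in C^2(\R^{N\times n}),\qquad |F(z)|\le L(1+|z|^p),\tag{H1}\label{H1}\\
 \int_{\R^n}\bigl[F(z+D\phi)-F(z)\bigr]\dd x\ge\lambda\int_{\R^n}\bigl(|D\phi|^2+|D\phi|^p\bigr)\dd x ,\tag{H2}\label{H2}
\end{gather}
for all matrices $z$ and all compactly supported Lipschitz maps $\phi$. In \cite{Ev} it is assumed in addition that
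\begin{equation}
 |D^2F(z)|\le L(1+|z|^{p-2}).\tag{H3}\label{H3}
\end{equation}
A map $u\in W^{1,p}_{\loc}(\Omega;\R^N)$ is a \emph{local minimizer} if it minimizes \eqref{functional} on each ball $B\Subset\Omega$ among maps with its own boundary values. Its \emph{singular set} $\Sigma_u$ consists of the points that have no neighbourhood on which $Du$ is H\"older continuous.

\begin{theorem}\label{main}
There is an absolute constant $N_0$ such that the following holds for all $n\ge2$ and $N\ge N_0$. Let $B$ be the unit ball of $\R^n$.
\begin{enumerate}
\item[(i)] Let $\Lambda\colon[0,\infty)\to[1,\infty)$ be any nondecreasing unbounded function. There are $F\in C^\infty(\R^{N\times n})$, satisfying \eqref{H2} with $p=2$ and
\[
 \nu|z|^2-L\le F(z)\le L(1+|z|^2),\qquad |D^2F(z)|\le L\,\Lambda(|z|)
\]
for some $\nu,L>0$, and a minimizer $u$ of $\mathcal F[\,\cdot\,;B]$ with
\[
 \dimH\Sigma_u=n .
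\]
\item[(ii)] For every $p>2$ there are a nonnegative $F\in C^\infty(\R^{N\times n})$, satisfying \eqref{H1}--\eqref{H3}, and a minimizer $u$ of $\mathcal F[\,\cdot\,;B]$ with $\dimH\Sigma_u=n$.
\end{enumerate}
In both cases $u$ is the only minimizer with its boundary values, it belongs to $W^{1,q}(B)$ for all $q<\infty$, and $\Sigma_u$ has dimension $n$ in every ball centred at one of its points.
\end{theorem}

Although no dimension bound holds, the singular set always satisfies more than $|\Sigma_u|=0$. We write $\mathcal H^{\mathsf g}$ for the Hausdorff measure with gauge $\mathsf g$.

\begin{theorem}\label{logthm}
Let $u$ be a local minimizer under \eqref{H1}--\eqref{H2}. Then
\[
 \int_{\Omega'}|Du(x+y)-Du(x)|^p\dd x\le C\Bigl(\log\frac1{|y|}\Bigr)^{-1/(p-1)}
\]
for every $\Omega'\Subset\Omega$ and all small $y$, with $C$ independent of $y$. Moreover,
\[
 \mathcal H^{\mathsf g}(\Sigma_u)=0\qquad\text{for }\ \mathsf g(r)=r^n\Bigl(\log\frac1r\Bigr)^{\gamma},\quad 0<\gamma<\frac1{p-1}.
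\]
\end{theorem}

\begin{theorem}\label{pcthm}
Let \eqref{H1} hold with $p=2$, and let $F-\lambda|\cdot|^2$ be polyconvex for some $\lambda>0$. There is $\sigma=\sigma(n,N,L/\lambda)>0$ such that every local minimizer satisfies
\[
 Du\in W^{s,2}_{\loc}(\Omega)\quad\text{for } 0<s<\sigma/2,\qquad \dimH\Sigma_u\le n-\sigma .
\]
\end{theorem}

\begin{remark}[Comparison with \cite{DKMS}]
The theorem of \cite{DKMS} assumes \eqref{H3}, coercivity, and a form of \eqref{H2} in which $|D\phi|^2$ carries the weight $(1+|z|^2)^{(p-2)/2}$. For $p=2$ the weight is trivial, and the integrand in Theorem~\ref{main}(i) meets every assumption of \cite{DKMS} except \eqref{H3}. Hence, for $p=2$ and $N\ge N_0$, a condition $|D^2F(z)|\le L\Lambda(|z|)$ with $\Lambda$ nondecreasing forces $\dimH\Sigma_u<n$ \emph{if and only if} $\Lambda$ is bounded. Part (ii) shows that for $p>2$ condition \eqref{H3} does not suffice with the unweighted quasiconvexity used by Evans. By Lemma~\ref{frostman}, the gradients in Theorem~\ref{main} have no fractional derivatives of any positive order. By Theorem~\ref{pcthm}, no example as in (i) can be strongly polyconvex.
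\end{remark}

\begin{remark}[Origins of the arguments]
We first build $u$, and then an integrand which vanishes exactly on the range of $Du$. Guerra and Tione \cite{GT} recently used this strategy, together with linear relations among minors, to produce a planar minimizer with a point singularity. Our map is singular on a Cantor set of dimension two, and $|Du|$ tends to infinity there. The main new point is Proposition~\ref{variance}: on the range of $Du$, the variance of any probability measure is controlled by its failure to commute with the $2\times2$ minors. The constant deteriorates at infinity, but as slowly as we like. To reconcile this with quadratic growth we use Lipschitz truncation, as Zhang \cite{Zh} did to construct quasiconvex functions of linear growth. This is the step at which polyconvexity is lost. The regularity argument for the resulting envelope follows Ball, Kirchheim and Kristensen \cite{BKK}.

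The use of Dorronsoro's estimate in this subject is due to \cite{KM}, and the passage from an integral over scales to a rate of decay is due to \cite{DKMS}. Theorems~\ref{logthm} and~\ref{pcthm} combine these ideas with two inequalities of Caccioppoli type that do not involve $D^2F$.
\end{remark}

\begin{remark}[What remains open]
We do not determine the optimal gauge in Theorem~\ref{logthm}. The proof of Theorem~\ref{main} gives $N_0=2356$ and says nothing about small $N$.
\end{remark}

\section{Preliminaries and known results}

We write $(f)_{x,r}$ for the mean of $f$ on $B(x,r)$, and
\begin{gather*}
 \mathbf E(x,r)=\fint_{B(x,r)}|Du-(Du)_{x,r}|^p\dd y,\\
 \beta(f;x,r)=\frac1r\,\min_{\ell\ \mathrm{affine}}\Bigl(\fint_{B(x,r)}|f-\ell|^p\dd y\Bigr)^{1/p}.
\end{gather*}
For a differentiable function $F$ on matrices we put
\[
 R_F(z,\xi)=F(z+\xi)-F(z)-\langle DF(z),\xi\rangle .
\]
We identify $\R^2$ with $\C$, and $\B$ is the open unit disc. For $f\colon\C\to\C$,
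\begin{equation}\label{wirt}
 |Df|^2=2|\partial f|^2+2|\bar\partial f|^2,\qquad \det Df=|\partial f|^2-|\bar\partial f|^2 .
\end{equation}
We call $\partial f$ and $\bar\partial f$ the conformal and anticonformal parts of the matrix $Df$. Finally, $Q=(0,1)^2$, and ``periodic'' means $\mathbb Z^2$-periodic.

\begin{lemma}[\cite{AF}; see also {\cite[Chapter 9]{Giusti}}]\label{epsreg}
Let $u$ be a local minimizer under \eqref{H1}--\eqref{H2}. If $(Du)_{x,r_m}$ is bounded and $\mathbf E(x,r_m)\to0$ along some sequence $r_m\to0$, then $x\notin\Sigma_u$.
\end{lemma}

\begin{lemma}[\cite{Dor}; see {\cite[Lemma 2.1]{DKMS}}]\label{dor}
If $p\ge2$ and $f\in W^{1,p}(\R^n;\R^N)$ has compact support, then
\[
 \int_0^\infty\int_{\R^n}\beta(f;x,r)^p\dd x\,\frac{\mathrm dr}r\le c(n,N,p)\|Df\|_{L^p}^p .
\]
\end{lemma}

\begin{lemma}[\cite{AF84,Zh}]\label{trunc}
For every periodic Lipschitz map $\phi\colon\R^2\to\R^N$ and every $T>0$ there is a periodic map $\tilde\phi$ with
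\[
 |D\tilde\phi|\le cT,\qquad |Q\cap\{\phi\ne\tilde\phi\}|\le\frac cT\int_{Q\cap\{|D\phi|>T\}}|D\phi|\dd x,
\]
where $c=c(N)$.
\end{lemma}

Here $\tilde\phi$ is a Lipschitz extension of $\phi$ from the subset of the torus on which the maximal function of $D\phi$ is at most $2T$.

\begin{lemma}[\cite{Dac}, {\cite[Appendix]{KP}}]\label{env}
Let $f\colon\R^{N\times2}\to\R$ be continuous. If the function
$z\mapsto\inf\{\int_Qf(z+D\phi)\dd x:\phi\in W^{1,\infty}_0(Q;\R^N)\}$
is finite, then it is continuous and quasiconvex.
\end{lemma}

\section{A map that blows up on a Cantor set}\label{s.map}

Sections \ref{s.map} and \ref{s.rigid} take place in the plane. The construction depends on a sequence of integers $n_k$, which will be fixed in Proposition~\ref{coercive}. Constants denoted by $c$ are absolute. Constants denoted by $c_k$ may depend on $k$, \emph{but never on the sequence $(n_i)$}.

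\subsection{Discs}
For each $k\ge0$, use Vitali's theorem to choose a finite family $\mathscr P_k$ of open discs of radius at most $1/2$. Their closures are disjoint and contained in $\B$, and their total area is $(1-\eps_k)\pi$ with $0<\eps_k\le2^{-k-1}$. Fix $\chi^k\in C_c^\infty(\B)$ equal to $1$ near all these closures. Let $n_k\ge\eps_{k+1}^{-2}$, and let $s(0),s(1),\dots$ be the nondecreasing sequence that takes each value $k\ge0$ exactly $n_k$ times.

The only disc of generation $0$ is $\B$. Given a disc $D=B(x_D,r_D)$ of generation $j$, put
\[
 t_D(x)=\frac{x-x_D}{r_D},\qquad \chi_D=\chi^{s(j)}\circ t_D .
\]
Its \emph{children} are the preimages under $t_D$ of the discs of $\mathscr P_{s(j)}$, and they have generation $j+1$. We call $s(j)$ the \emph{stage} of $D$, and we denote the parent of $D$ by $D^*$. Let $U_j$ be the union of the discs of generation $j$. Then $\overline{U_{j+1}}\subset U_j$. Set
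\[
 S=\bigcap_jU_j,\qquad W_D=D\setminus\overline{U_{j+2}} .
\]
The open sets $W_D$ cover $\B\setminus S$. Two different ones meet only if one disc is a child of the other.

\begin{lemma}\label{cantor}
We have $\sum_j|U_j|^{1/q}<\infty$ for all $q\ge1$, and $\dimH(S\cap D)=2$ for every disc $D$ of the construction.
\end{lemma}

\begin{proof}
We have $|U_j|=\pi\prod_{i<j}(1-\eps_{s(i)})$, and $\eps_{s(i)}\ge i^{-1/2}$ for $i\ge n_0$. This gives the first claim. Let $\mu$ be the measure on $S$ with $\mu(D)=|D|/|U_j|$ for all discs of generation $j$. These discs have radius at most $2^{-j}$. Those which meet a given set $A$ of diameter at most $2^{-j}$ lie in a ball of radius $3\cdot2^{-j}$, so $\mu(A)\le c\,4^{-j}/|U_j|$. Since $\eps_{s(i)}\to0$, for every $\eps>0$ we have $|U_j|\ge2^{-\eps j}$ for large $j$. The mass distribution principle gives the second claim.
\end{proof}

\subsection{Labels}
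Number the elements of the disjoint union of the families $\mathscr P_k$ by the positive integers. For a disc $D$ of generation $j\ge1$, let $\iota(D)$ be the number of $t_{D^*}(D)\in\mathscr P_{s(j-1)}$. Define $\zeta'_D,\zeta''_j\in[0,1]$ by
\begin{equation}\label{labels}
 \zeta'_{\B}=0,\qquad \zeta'_D=4^{-\iota(D)}(1+\zeta'_{D^*}),\qquad \zeta''_j=4^{-1-s(j)}(1+\zeta''_{j+1}).
\end{equation}
The last relation defines $\zeta_j''$ as a convergent series. The \emph{label} of $D$ is the complex number $\zeta_D$ with real part $\zeta'_D$ and imaginary part $\zeta''_j$. For $j\ge2$, the \emph{record} of $D$ is
\[
 \bigl(\iota(D^*),\ \iota(D),\ s(j),\ s(j+1),\ s(j+2),\ j\bmod2\bigr).
\]
Discs of stage at most $k+1$ have their records in a finite set which is independent of $(n_i)$. The intervals $[4^{-m},2\cdot4^{-m}]$, $m\ge1$, are pairwise disjoint. Hence \eqref{labels} shows that two such discs, with generations of the same parity, satisfy
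\begin{equation}\label{separate}
 |\zeta_D-\zeta_{D'}|\ge1/c_k\qquad\text{if their records differ.}
\end{equation}

\subsection{Patches}
Let $D$ have generation $j\ge1$. The function
\[
 \theta_D=\chi_D-\sum_{D'\text{ child of }D}\chi_{D'}
\]
has compact support in $W_D$, and these functions add up to $1$ on $U_2\setminus S$. Let $\ell_D$ be the real affine function with $\ell_D(x_D)=0$ and $\nabla^\perp\ell_D=(x_D-x_{D^*})/2$, where $\nabla^\perp=(-\partial_2,\partial_1)$. On $\B\setminus S$ define
\[
 \Xi(x)=\frac x2-\sum_{D\ne\B}\nabla^\perp(\chi_D\ell_D)(x),\qquad\text{so that }\ \dv\Xi=1 .
\]
The terms coming from the ancestors of $D$ telescope on $D$. Thus, on $W_D$,
\[
 \Xi=\frac{x-x_{D^*}}2-\nabla^\perp(\chi_D\ell_D)-\sum_{D'\text{ child of }D}\nabla^\perp(\chi_{D'}\ell_{D'}) .
\]
It follows that $\theta_D\Xi/r_D$ is a smooth function of $t_D$ which depends only on $\iota(D)$, $s(j)$ and $s(j+1)$.

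Choose $\rho>0$, depending only on $s(j)$ and $s(j+1)$, with the following property. Whenever a disc $G=B(x_D+r_D\rho\,m,\ r_D\rho)$ with $m\in\mathbb Z^2$ meets $\supp\theta_D$, the closure of the concentric disc $3G$ lies in $W_D$. We call these discs $G=B(x_G,r_G)$ the \emph{patches} of $D$. The \emph{colour} of $G$ is
\[
 \bigl(m\bmod7\mathbb Z^2,\ \ j\bmod 2,\ \ s(j)\bmod3\bigr).
\]
There are $294$ colours. If $G\ne G'$ have the same colour, then $3G\cap3G'=\emptyset$.

\subsection{The map}
Fix $\kappa\in C_c^\infty(\B)$ with $\sum_{m\in\mathbb Z^2}\kappa(\cdot-m)=1$. Fix also a smooth nonincreasing function $\tau$ with $\tau=1$ on $(-\infty,1]$ and $\tau=0$ on $[2,\infty)$. Given a patch $G$ of a disc $D$ of generation $j$, write $y=(x-x_G)/r_G$ and define four maps from $\C$ to $\C$:
\begin{align*}
 \psi_G&=\delta_{s(j)}\,\kappa(y)\,\theta_D\,\Xi, &
 b_G&=\tau(|y|)\,(x-x_G),\\
 f_G&=\tau(|y|-1)\,\frac{r_D}2\bigl(t_D(x)^2-t_D(x_G)^2\bigr), &
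 g_G&=\tau(|y|-1)\,\zeta_D\,(x-x_G).
\end{align*}
The number $\delta_k\in(0,1]$ is chosen so small that $|D\psi_G|\le1$ for all patches of discs of stage $k$, and that the gradient of $t\mapsto\delta_k\chi^k(t)t$ has norm at most $1$. Only finitely many profiles are involved, so $\delta_k$ can be chosen independently of $(n_i)$. All four maps are supported in $\overline{3G}$ and have gradients bounded by $c$.

For a colour $i$, let $\psi_i,b_i,f_i,g_i$ be the sums of these maps over all patches of colour $i$. Let $v$ be the map with values in $\R^{8\cdot294}$ whose components are all these sums. Finally, put
\[
 u=(u_0,w,v),\qquad u_0(x)=\frac{x^2}2,\qquad w(x)=\sum_{j\ge0}\ \sum_{D\text{ of generation }j}\delta_{s(j)}\,\chi_D(x)\,(x-x_D).
\]
So $u$ takes values in $\R^{N_0}$ with $N_0=2356$. We split matrices accordingly, $z=(z^0,z^w,z^v)$. Let $\Pi$ be the orthogonal projection which deletes the conformal parts of $z^0$ and $z^w$. The \emph{height} $\hh(z)$ is the real part of the conformal part of $z^w$; note that $|\hh(z)|\le|z|$.

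\begin{lemma}\label{map}
The map $u$ is smooth on $\B\setminus S$ and lies in $W^{1,q}(\B)$ for all $q<\infty$. Moreover:
\begin{enumerate}
\item[(a)] $|\Pi Du|\le R$ on $\B\setminus S$, where $R$ is an absolute constant.
\item[(b)] If $D$ has generation $j$, then $|\hh(Du)-M_j|\le2$ on $W_D$, where $M_j=\sum_{i<j}\delta_{s(i)}$.
\item[(c)] Let $D,D'$ have stages at most $k+1$, and generations at least $2$ and of the same parity. Then, for $x\in W_D$ and $x'\in W_{D'}$,
\[
 |\Pi Du(x)-\Pi Du(x')|\le c_k\bigl(|t_D(x)-t_{D'}(x')|+|\zeta_D-\zeta_{D'}|\bigr).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The contribution of generation $j$ to $(w,v)$ is smooth and compactly supported in $U_j$, and its gradient is bounded by $c$. Lemma~\ref{cantor} then gives the first assertions. On $W_D$, the ancestors of $D$ contribute $M_jI$ to $Dw$. The only other contributions come from $D$ and from at most one child. Hence $|Dw-M_jI|\le2$ there. Since $\bar\partial u_0=0$ and $|Dv|\le c$, this proves (a) and (b).

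On $W_D$, only $D^*$, $D$ and the children of $D$ contribute to $\Pi Du$. The record of $D$ determines these discs in the coordinate $t_D$, together with their patches, the colours, and all the profiles except for the labels. By \eqref{labels}, it also determines the labels of $D^*$ and of the children as real affine functions of $\zeta_D$. Therefore $\Pi Du=\Phi(t_D,\zeta_D)$ on $W_D$, where $\Phi$ is a smooth function on $\C^2$ that depends only on the record. This proves (c) when the two records agree. When they differ, use (a) and \eqref{separate}.
\end{proof}

If $n_k\delta_k\ge1$ for all $k$, as will be the case, then $M_j\to\infty$. By (b), $|Du(x)|\to\infty$ as $\dist(x,S)\to0$. Consequently the set
\[
 K=Du\bigl(\overline{U_3}\setminus S\bigr)\subset\R^{N_0\times2}
\]
is closed. We write $d=\dist(\cdot,K)$.

\section{A rigidity estimate for the range of the gradient}\label{s.rigid}

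For a bounded random matrix $Y$ with rows $Y^l\in\R^2$, let
\[
 \Var Y=\E|Y-\E Y|^2,\qquad \Def Y=\max_{l,l'}\bigl|\E\bigl(Y^l\wedge Y^{l'}\bigr)-\E Y^l\wedge\E Y^{l'}\bigr| .
\]
Both quantities are unchanged if a constant matrix is added to $Y$. For $k\ge1$, let $\mathcal W_k$ be the set of points $x\in\overline{U_3}\setminus S$ such that every disc $D$ with $x\in W_D$ has stage $k-1$, $k$ or $k+1$. It is nonempty, and all these discs have generation at least $2$.

\begin{proposition}\label{variance}
Every random variable $x$ with values in $\mathcal W_k$ satisfies
\[
 \Var\Pi Du(x)\le c_k\Def Dv(x).
\]
\end{proposition}

\begin{proof}
Write $\Delta=\Def Dv(x)$.

\emph{Step 1: Selecting a colour.} Among the patches that meet $\mathcal W_k$, the colour $i$ determines the stage, and hence the factor $\delta_{s(j)}$, which we denote by $\delta(i)$. The functions $\kappa(y)\theta_D$ add up to $1$ on $U_2\setminus S$. Therefore
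\[
 \sum_i\delta(i)^{-1}\dv\psi_i=\dv\Xi=1\qquad\text{on }\mathcal W_k .
\]
Taking expectations, we find a colour $i$ and a row $P$ of $D\psi_i(x)$ with $|\E P|\ge1/c_k$.

\emph{Step 2: Concentration on that colour.} Let $B=I-Db_i(x)$. If $P\ne0$, then $x$ lies in a patch of colour $i$, and so $B=0$. Thus $B^l\wedge P=0$ identically, for both rows $B^l$ of $B$. It follows that $|\E B^l\wedge\E P|\le\Delta$. In other words, the components of the rows of $\E B$ orthogonal to $\E P$ are at most $c_k\Delta$. Since $B$ is bounded, $|\det\E B|\le c_k\Delta$, and hence
\[
 \E\det B\le c_k\Delta .
\]
Let $\mathcal A$ be the event that $x\in2G$ for some patch $G$ of colour $i$. Outside $\mathcal A$ we have $B=I$. On $2G$ the eigenvalues of $B$ are $1-\tau(|y|)$ and $1-\tau(|y|)-|y|\tau'(|y|)$, which are nonnegative. We conclude that
\begin{equation}\label{conc}
 \PP(\mathcal A^c)\le\E\det B\le c_k\Delta .
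\end{equation}

\emph{Step 3: Concentration at a point.} If $G$ is a patch of $D$ with colour $i$, then on $2G$
\[
 \bar\partial f_i=\bar\partial g_i=0,\qquad \partial f_i=t_D,\qquad\partial g_i=\zeta_D .
\]
By \eqref{wirt} and \eqref{conc},
\[
 \Var\partial f_i(x)\le\Var\bar\partial f_i(x)+\Delta\le c\,\PP(\mathcal A^c)+\Delta\le c_k\Delta ,
\]
and the same holds for $g_i$. Let $x'$ be an independent copy of $x$. Apply Lemma~\ref{map}(c) when $\mathcal A$ occurs for both copies, and Lemma~\ref{map}(a) otherwise. This gives
\begin{align*}
 2\Var\Pi Du(x)&=\E|\Pi Du(x)-\Pi Du(x')|^2\\
 &\le c_k\bigl(\Var\partial f_i(x)+\Var\partial g_i(x)+\PP(\mathcal A^c)\bigr)\le c_k\Delta .\qedhere
\end{align*}
\end{proof}

We now combine the estimates for the different values of $k$. Write $\langle z\rangle=(1+|z|^2)^{1/2}$. Given a nondecreasing unbounded function $\alpha\colon[0,\infty)\to[1,\infty)$, set
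\begin{equation}\label{defH}
 a(z)=\alpha(\langle z\rangle),\qquad H(z)=d(z)^2+a(z)\,\frac{d(z)^2}{1+d(z)^2}.
\end{equation}

\begin{proposition}\label{coercive}
The integers $n_k$ can be chosen so that, for some $\lambda>0$,
\begin{equation}\label{key}
 4\lambda\int_Q|D\phi|^2\dd x\le\int_QH(z+D\phi)\dd x
\end{equation}
for all $z\in\R^{N_0\times2}$ and all periodic Lipschitz maps $\phi$.
\end{proposition}

\begin{proof}
Let $T_k\ge1$ be a nondecreasing sequence, to be fixed in Step 4. Let $h_k$ be the value of $M_j$ at the first generation of stage $k$. We take the $n_k$ so large that
\begin{equation}\label{long}
 h_k-h_{k-1}=n_{k-1}\delta_{k-1}\ge2T_k+3\qquad(k\ge1).
\end{equation}
Regard $Q$ as a probability space, and write $Z=z+D\phi$, $V=\E|D\phi|^2$ and $d=d(Z)$. Choose measurably $x^*\in\overline{U_3}\setminus S$ with $|Z-Du(x^*)|=d$.

\emph{Step 1: Reductions.} The Jacobians of $\phi^0$ and $\phi^w$ have mean zero. By \eqref{wirt}, $V\le2\Var\Pi Z$, and so
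\begin{equation}\label{red}
 V\le4\,\E d^2+4\Var\Pi Du(x^*).
\end{equation}
If $\E d^2\ge1$, then $V\le4(1+R^2)\E d^2$ and we are done. We therefore assume $\E d^2<1$, which implies $|z^v|\le R+1$.

Choose $k\ge2$ with $h_k\le\hh(z)<h_{k+1}$, or $k=1$ if $\hh(z)<h_2$. Suppose that $x^*\notin\mathcal W_k$. By Lemma~\ref{map}(b), the height of $Du(x^*)$ is either at least $h_{k+2}-2$, or at most $h_{k-1}+2$. The second case occurs only if $k\ge2$. In view of \eqref{long},
\begin{equation}\label{out}
 \{x^*\notin\mathcal W_k\}\subset\{d>1\}\cup\{|D\phi|\ge T_k\}.
\end{equation}
Let $x=x^*$ where $x^*\in\mathcal W_k$, and let $x$ be a fixed point of $\mathcal W_k$ elsewhere. Set
\[
 e^2=\E\min\{d,d^2\}+T_k^{-2}V .
\]
By \eqref{out} and Chebyshev's inequality, $\PP(x\ne x^*)\le e^2$.

\emph{Step 2: Truncation.} Apply Lemma~\ref{trunc} to $\phi^v$ with $T=4R+4$, and put $X=z^v+D\tilde\phi^v$. Where $|D\phi^v|>T$ we have $d\ge|D\phi^v|/2>1$. Hence
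\[
 |X|\le c,\qquad \PP(X\ne Z^v)\le c\,\E\bigl[d\,\mathbf 1_{\{d>1\}}\bigr]\le ce^2 .
\]
Moreover $\Def X=0$, since minors are null Lagrangians. Let $Y=Dv(x)$. On the event where $X=Z^v$, $x=x^*$ and $d\le1$, we have $|X-Y|\le d$. On the complementary event, $|X-Y|\le c$. Thus
\[
 \E|X-Y|^2\le ce^2 .
\]

\emph{Step 3: Use of the minors.} Each expression in the definition of $\Def Y$ is a quadratic form in $Y-\E Y$, which is bounded on $L^2$ and vanishes at $X-\E X$. Therefore
\[
 \Def Y\le c\bigl(e\sqrt{\Var Y}+e^2\bigr).
\]
Since $\Var Y\le\Var\Pi Du(x)$, Proposition~\ref{variance} and Young's inequality give $\Var\Pi Du(x)\le c_ke^2$. The same bound holds for $x^*$, because $\Pi Du$ is bounded and $\PP(x\ne x^*)\le e^2$. By \eqref{red}, there is a constant $\Gamma_k\ge1$, \emph{independent of the sequences $(n_i)$ and $(T_i)$}, such that
\begin{equation}\label{almost}
 V\le4\,\E d^2+\Gamma_ke^2\le5\,\E d^2+\Gamma_k^2\,\E\min\{d^2,1\}+\Gamma_kT_k^{-2}V .
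\end{equation}
In the last step we used $\Gamma_kd\le d^2+\Gamma_k^2$ on the set $\{d>1\}$.

\emph{Step 4: Choice of the parameters.} Choose $T_k\ge2\Gamma_k$ with $\alpha(T_k)\ge\Gamma_k^2$. If $k=1$, then \eqref{almost} gives $V\le c\,\Gamma_1^2\,\E H(Z)$. Let $k\ge2$. Where $|D\phi|<T_k$ we have $|Z|\ge h_k-T_k\ge T_k$, and so $a(Z)\ge\Gamma_k^2$. Hence
\[
 \Gamma_k^2\,\E\min\{d^2,1\}\le\E\bigl[a(Z)\min\{d^2,1\}\bigr]+\Gamma_k^2T_k^{-2}V .
\]
Inserting this in \eqref{almost} yields $V\le5\,\E H(Z)+V/2$. This proves \eqref{key}.
\end{proof}

\section{The integrand and the proof of Theorem \ref{main}}

In this section constants may depend on all the choices made so far. Given $\Lambda$ as in Theorem~\ref{main}, choose a smooth, concave, nondecreasing and unbounded function $\alpha\ge1$, with bounded first and second derivatives, such that $\alpha\le c\Lambda$. A mollified piecewise linear function with rapidly decreasing slopes will do. Then
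\[
 a(z)\le c\min\{\Lambda(|z|),\langle z\rangle\},\qquad |Da|+|D^2a|\le c .
\]
Let $u$, $K$ and $H$ be as in Proposition~\ref{coercive}. Fix a disc $D_0$ of generation $4$, and let $K_0=Du(\overline{D_0}\setminus S)$. This is a closed subset of $K$. Since $\partial u_0(x)=x$, near each point of $K_0$ the set $K$ is the graph of a smooth map. Hence $d^2$ and $H$ are smooth near $K_0$. We also have
\begin{gather}
 0\le H(z)\le c\langle z\rangle^2,\qquad |H(z)-H(z')|\le c\bigl(\langle z\rangle+\langle z'\rangle\bigr)|z-z'|,\label{Hlip}\\
 H(z+\xi)+H(z-\xi)-2H(z)\le c\,a(z)|\xi|^2\qquad\text{for }|\xi|\le1 .\label{Hsemi}
\end{gather}
To see \eqref{Hsemi}, replace $d$ in \eqref{defH} by $|\cdot-A|$, where $A\in K$ is nearest to $z$. The resulting function touches $H$ from above at $z$, and its Hessian is bounded by $ca$.

\begin{proposition}\label{integrand}
There is a smooth function $F\ge0$ on $\R^{N_0\times2}$ such that $F-\lambda|\cdot|^2$ is quasiconvex, $K_0\subset\{F=0\}\subset K$, and
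\[
 \tfrac14|\Pi z|^2-c\le F(z)\le c\langle z\rangle^2,\qquad |D^2F(z)|\le c\,a(z).
\]
\end{proposition}

\begin{proof}
\emph{Step 1: An envelope.} Define
\[
 F_0(z)=\inf_{\phi\in W^{1,\infty}_0(Q)}\int_Q\bigl[H(z+D\phi)-2\lambda|D\phi|^2\bigr]\dd x .
\]
By \eqref{key}, the integral satisfies
\begin{equation}\label{half}
 \int_Q\bigl[H(z+D\phi)-2\lambda|D\phi|^2\bigr]\dd x\ge\frac12\int_QH(z+D\phi)\dd x\ge2\lambda\int_Q|D\phi|^2\dd x .
\end{equation}
Thus $0\le F_0\le H$. Lemma~\ref{env}, applied to $H-2\lambda|\cdot|^2$, shows that $F_0-2\lambda|\cdot|^2$ is quasiconvex. Since $d(z)\ge|\Pi z|-R$, Jensen's inequality gives $F_0(z)\ge\frac12(|\Pi z|-R)_+^2$. If $F_0(z)=0$, then \eqref{half} shows that along a minimizing sequence $D\phi\to0$ and $d(z+D\phi)\to0$ in $L^2$. Hence $\{F_0=0\}=K$.

\emph{Step 2: Second derivatives.} By \eqref{half}, almost optimal maps $\phi$ satisfy $\|D\phi\|_{L^2}\le c\langle z\rangle$. By concavity of $\alpha$ they also satisfy $\int_Qa(z+D\phi)\dd x\le c\,a(z)$. Using the same $\phi$ at $z\pm\xi$, we see that $F_0$ inherits \eqref{Hsemi}. So $D^2F_0\le c\,a\,\mathrm{Id}$ in the sense of distributions. Being quasiconvex, $F_0$ is convex in each entry, so the trace of $D^2F_0$ is nonnegative. It follows that $F_0\in C^{1,1}_{\loc}$ and $|D^2F_0|\le c\,a$ almost everywhere.

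\emph{Step 3: $F_0=H$ near $K_0$.} Let $A\in K_0$, so that $H(A)=0$ and $DH(A)=0$. We claim that, for $z$ close enough to $A$,
\begin{equation}\label{near}
 R_H(z,\xi)\ge H(A+\xi)-2\lambda|\xi|^2\qquad\text{for all }\xi .
\end{equation}
By Taylor's formula and the continuity of $D^2H$ near $A$, there is $\rho>0$ such that \eqref{near} holds whenever $|\xi|\le\rho$ and $|z-A|\le\rho$. By \eqref{Hlip},
\[
 |R_H(z,\xi)-H(A+\xi)|\le c(A)\,|z-A|\,(1+|\xi|)
\]
for $z$ near $A$. This gives \eqref{near} for $|\xi|\ge\rho$ when $|z-A|$ is small. Now take $\xi=D\phi$ in \eqref{near}, integrate, and apply \eqref{key} at $A$. We obtain
\[
 \int_QH(z+D\phi)\dd x-H(z)\ge2\lambda\int_Q|D\phi|^2\dd x ,
\]
that is, $F_0(z)=H(z)$. In particular, $F_0$ is smooth near $K_0$.

\emph{Step 4: Smoothing.} Take a smooth, locally finite partition of unity $(\eta_i)_{i\ge0}$ on $\R^{N_0\times2}$ with the following properties: $\eta_0=1$ near $K_0$, the function $F_0$ is smooth near $\supp\eta_0$, and $\eta_i$ has compact support for $i\ge1$. For $i\ge1$, let $F_i$ be a mollification of $F_0$ at a scale $r_i\le1$. Put $\gamma_i=F_i-F_0$ and
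\[
 F=\sum_{i\ge0}\eta_iF_i=F_0+\sum_{i\ge1}\eta_i\gamma_i .
\]
Then $F$ is smooth and nonnegative, $K_0\subset\{F=0\}\subset K$, and the asserted bounds on $F$ hold. By Step 2, $|\gamma_i|+|D\gamma_i|\le c\,r_i\langle z\rangle$. If the $r_i$ are small enough, the terms of $D^2F$ that contain derivatives of the $\eta_i$ add up to at most $1$, and so $|D^2F|\le c\,a$.

It remains to check quasiconvexity. We have
\[
 R_F(z,\xi)=\sum_{i\ge0}\eta_i(z)R_{F_i}(z,\xi)+\sum_{i\ge1}J_i(z,\xi),
\]
where
\begin{align*}
 J_i(z,\xi)&=\bigl(\eta_i(z+\xi)-\eta_i(z)\bigr)\gamma_i(z+\xi)-\gamma_i(z)\langle D\eta_i(z),\xi\rangle\\
 &=R_{\eta_i}(z,\xi)\,\gamma_i(z+\xi)+\langle D\eta_i(z),\xi\rangle\bigl(\gamma_i(z+\xi)-\gamma_i(z)\bigr).
\end{align*}
Use the first expression if $z\in\supp\eta_i$ and $|\xi|\ge1$, and the second one otherwise. This shows that $|J_i|\le C_ir_i|\xi|^2$ for all $z$ and $\xi$, with $C_i$ independent of $r_i$. Choose the $r_i$ so that also $\sum_iC_ir_i\le\lambda$. Each $F_i-2\lambda|\cdot|^2$ is quasiconvex. Hence
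\[
 \int_QR_F(z,D\phi)\dd x\ge\lambda\int_Q|D\phi|^2\dd x\qquad\text{for all }\phi\in W^{1,\infty}_0(Q).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We begin with $n=2$ and $N=N_0$, on the disc $D_0$. Let $F$ be given by Proposition~\ref{integrand}. Since $|S|=0$, we have $F(Du)=0$ almost everywhere in $D_0$, so $u$ is a minimizer. Any other minimizer $\tilde u$ with the same boundary values has $D\tilde u\in K$ almost everywhere. Then $\bar\partial\tilde u_0=0$, so $\tilde u_0=u_0$. A matrix of $K$ is determined by the conformal part of its first block, and therefore $D\tilde u=Du$. The map $u$ is smooth outside $S$, and $Du$ is essentially unbounded near each point of $S$. So $\Sigma_u=S\cap D_0$, and Lemma~\ref{cantor} gives the claims about its dimension.

For (i), take the integrand $F(z)+\frac18(\det z^0+\det z^w)$. Adding a null Lagrangian affects neither the minimizers nor \eqref{H2}. By \eqref{wirt} and the lower bound on $F$, the new integrand is at least $\nu|z|^2-L$. Its Hessian is bounded by $c\,a\le c\Lambda(|z|)$.

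For (ii), take $\Lambda(t)=\log(e+t)$. Let $\vartheta$ be a smooth convex function on $[0,\infty)$ with $\vartheta=0$ on $[0,R]$ and $\vartheta''(t)=t^{p-2}$ for $t\ge R+1$. Put $\Theta(z)=\vartheta(|\Pi z|)$. Then $\Theta\ge0$, $\Theta=0$ on $K$, and $|D^2\Theta|\le c\langle z\rangle^{p-2}$. Furthermore,
\[
 D^2\Theta(z)[\xi,\xi]\ge\bigl(c^{-1}|\Pi z|^{p-2}-c\bigr)|\Pi\xi|^2,
\]
and hence $R_\Theta(z,\xi)\ge c^{-1}|\Pi\xi|^p-c|\xi|^2$. The $L^p$ bound for the Beurling transform \cite{AIM} gives $\|D\phi\|_{L^p}\le c\|\Pi D\phi\|_{L^p}$ for compactly supported $\phi$. So, for a large constant $C$, the integrand $CF+\Theta$ satisfies \eqref{H1}--\eqref{H3}. It is nonnegative and has the same zero set as $F$, so $u$ is again the only minimizer.

For general $n$ and $N$, let $z'$ be the upper left $N_0\times2$ block of $z$, and let $z''$ collect the remaining entries. Evaluate the integrand just constructed at $z'$, and add $\langle z''\rangle^p-1$. Condition \eqref{H2} follows from Fubini's theorem. Regard $u$ as a function of $(x_1,x_2)$ on $D_0\times\R^{n-2}$, and append zero components. The argument above, applied on two-dimensional slices, shows that it is the only minimizer in every ball contained in this cylinder. Its singular set is $(S\cap D_0)\times\R^{n-2}$. Take a ball centred at a singular point and rescale.
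\end{proof}

\section{A modulus of continuity and the proofs of Theorems \ref{logthm} and \ref{pcthm}}

Let $u$ be a local minimizer under \eqref{H1}--\eqref{H2}. Fix a ball $B(x_0,4R_0)\Subset\Omega$ and a radially nonincreasing function $\eta\in C_c^\infty(B(x_0,R_0))$ which equals $1$ on $B_0=B(x_0,R_0/2)$. Put
\[
 U=\eta u,\qquad \omega(r)=\sup_{|y|\le r}\|DU(\cdot+y)-DU\|_{L^p}^p,\qquad \mathbf B(r)=\int_{\R^n}\beta(U;x,r)^p\dd x .
\]
The function $\omega$ is bounded and nondecreasing. From now on $r$ is small compared with $R_0$. Constants $c$ depend only on $n,N,p$ and $L/\lambda$, while constants $C$ may also depend on $F$, $u$ and $\eta$. We write $f_r=f*\varrho_r$, where $\varrho_r=r^{-n}\varrho(\cdot/r)$ and $\varrho$ is a smooth radial mollifier which is supported in the closed unit ball and positive in its interior.

\begin{lemma}\label{three}
We have
\begin{gather}
 \omega(r)\le c\int\eta^p\,\mathbf E(x,2r)\dd x+Cr^p,\label{one}\\
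 \int\eta^p\beta(u;x,r)^p\dd x\le c\,\mathbf B(r)+Cr^p,\label{two}\\
 \int_0^r\mathbf B(t)\,\frac{\mathrm dt}t\le c\,\omega(r).\label{tail}
\end{gather}
\end{lemma}

\begin{proof}
Let $|y|\le r$. Since $u\otimes D\eta\in W^{1,p}$ and $\eta$ is Lipschitz,
\[
 \|DU(\cdot+y)-DU\|^p_{L^p}\le c\int\eta^p|Du(\cdot+y)-Du|^p\dd x+Cr^p .
\]
Write the last integral as the integral over $x$ of averages on $B(x,r)$. Replace $\eta$ by $\eta(x)$ in each average, at a total cost of $Cr^p$. This gives \eqref{one}.

Next, $\eta(x)u=U-(\eta-\eta(x))u$, and Poincar\'e's inequality gives
\[
 \beta\bigl((\eta-\eta(x))u;x,r\bigr)^p\le Cr^p\fint_{B(x,r)}\bigl(|u|^p+|Du|^p\bigr)\dd y .
\]
This proves \eqref{two}.

Finally, split $U=(U-U_r)+U_r$. Lemma~\ref{dor} applies to the first part, and $\|DU-DU_r\|_{L^p}^p\le\omega(r)$. For the second part, Poincar\'e's inequality gives
\[
 \int\beta(U_r;x,t)^p\dd x\le c\,t^p\|D^2U_r\|_{L^p}^p\le c\,(t/r)^p\,\omega(r).
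\]
Integrating over $0<t<r$ we obtain \eqref{tail}.
\end{proof}

\begin{lemma}\label{frostman}
Let $\mathsf g$ be a doubling gauge, and suppose that for some sequence $r_m\downarrow0$
\[
 \sum_m\bigl(r_{m+1}^{-n}\,\mathsf g(r_{m+1})\,\omega(2r_m)\bigr)^{1/p}<\infty .
\]
Then $\mathcal H^{\mathsf g}(\Sigma_u\cap B_0)=0$. In particular, if $\omega(r)\le Cr^\sigma$ with $0<\sigma<n$, then $\dimH(\Sigma_u\cap B_0)\le n-\sigma$.
\end{lemma}

\begin{proof}
Otherwise Frostman's lemma \cite[Section II]{Car} provides a nonzero measure $\mu$, with compact support in $\Sigma_u\cap B_0$, such that $\mu(B(x,r))\le\mathsf g(r)$ for all small balls. Let
\[
 I_m(x)=\fint_{B(x,r_{m+1})}|DU-(DU)_{x,r_m}|^p\dd y .
\]
By Jensen's inequality and Fubini's theorem,
\begin{align*}
 \int I_m\dd\mu&\le c\int\fint_{B(x,r_{m+1})}\fint_{B(y,2r_m)}|DU(y)-DU(y')|^p\dd y'\dd y\dd\mu(x)\\
 &\le c\,r_{m+1}^{-n}\,\mathsf g(r_{m+1})\,\omega(2r_m).
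\end{align*}
Hence $\sum_mI_m(x)^{1/p}<\infty$ for $\mu$-almost every $x$. At such a point the means $(Du)_{x,r_m}$ converge and $\mathbf E(x,r_m)\to0$. This contradicts Lemma~\ref{epsreg}. For the last claim, take $r_m=2^{-m}$ and $\mathsf g(r)=r^{n-\sigma'}$ with $\sigma'<\sigma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{logthm}]
\emph{Step 1: A Caccioppoli inequality.} We claim that for every integer $k\ge1$
\begin{equation}\label{cacc}
 \mathbf E(x,r)\le\frac ck\fint_{B(x,2r)}(1+|Du|^p)\dd y+c\,k^{p-1}\beta(u;x,2r)^p .
\end{equation}
Let $\ell$ attain the minimum in $\beta(u;x,2r)$, and let $A=D\ell$. Then $|A|^p\le c\fint_{B(x,2r)}|Du|^p\dd y$. Set $B^i=B(x,r+ir/k)$. For $1\le i\le k$, let $\phi$ be the product of $u-\ell$ with a cut-off function which is supported in $B^i$, equals $1$ on $B^{i-1}$, and has gradient at most $2k/r$. By density, \eqref{H2} applies to $\phi$. Adding the minimality inequality, we find
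\[
 \lambda\int_{B^0}|Du-A|^p\dd y\le\int_{B^i}\bigl[F(A+D\phi)-F(Du)+F(Du-D\phi)-F(A)\bigr]\dd y .
\]
The integrand on the right vanishes on $B^{i-1}$. By \eqref{H1}, the integral is at most
\[
 cL\int_{B^i\setminus B^{i-1}}\Bigl(1+|A|^p+|Du|^p+k^p\,\frac{|u-\ell|^p}{r^p}\Bigr)\dd y .
\]
Averaging over $i$ gives \eqref{cacc}.

\emph{Step 2: Integration over scales.} By \eqref{one}, \eqref{cacc} and \eqref{two},
\[
 \omega(t)\le\frac Ck+Ck^{p-1}\bigl(\mathbf B(4t)+t^p\bigr).
\]
We optimize in $k$, and use the boundedness of $\omega$ when $\mathbf B(4t)+t^p>1$. This yields $\omega(t)^p\le C(\mathbf B(4t)+t^p)$. Integrate with respect to $\mathrm dt/t$ over $(r^2,r/4)$ and apply \eqref{tail}:
\[
 \omega(r^2)^p\log\frac1{4r}\le C\bigl(\omega(r)+r^p\bigr).
\]
For $Y(r)=\omega(r)(\log(1/r))^{1/(p-1)}$ this gives $Y(r^2)^p\le C(Y(r)+1)$. So $Y$ is bounded along the sequence $r_m=\exp(-2^m)$. Since $\omega$ is monotone,
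\[
 \omega(r)\le C\Bigl(\log\frac1r\Bigr)^{-1/(p-1)}
\]
for all small $r$. Lemma~\ref{frostman}, with the same sequence $r_m$, applies to $\mathsf g(r)=r^n(\log(1/r))^\gamma$ whenever $\gamma<1/(p-1)$. A covering argument completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{pcthm}]
Now $p=2$, and \eqref{H2} holds with $\lambda/2$ in place of $\lambda$.

\emph{Step 1: Supporting null Lagrangians.} At each matrix $A$, the polyconvex function $F-\lambda|\cdot|^2$ is touched from below by an affine combination of minors \cite[Chapter 5]{Dac}. This polynomial is at most $L(1+|z|^2)$, and its homogeneous components are harmonic. A nonpositive harmonic polynomial that vanishes at the origin is zero, so the degree is at most two. The quadratic part $q_A$ has trace zero and satisfies $q_A(\xi)\le L|\xi|^2$. Hence its coefficients are bounded by $cL$, uniformly in $A$. Thus, for some matrix $P_A$ and all $z$,
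\begin{equation}\label{support}
 F(z)\ge F(A)+\langle P_A,z-A\rangle+\lambda|z-A|^2+q_A(z-A).
\end{equation}

\emph{Step 2: Comparison with the mollification.} Fix $x$, let $A=Du_r(x)$, and put
\[
 \mathcal E(x)=\int\varrho_r(x-y)|Du(y)-A|^2\dd y\ge c^{-1}\mathbf E(x,r/2).
\]
Let $\ell_0$ attain the minimum in $\beta=\beta(u;x,r)$. An integration by parts gives $|A-D\ell_0|\le c\beta$. So there is an affine map $\ell$ with $D\ell=A$ and $\fint_{B(x,r)}|u-\ell|^2\dd y\le c\,r^2\beta^2$. The form $q_A$ is a combination of Jacobians, and $|D\varrho|^2\le c\varrho$. Integrating by parts again,
\begin{align*}
 \Bigl|\int\varrho_r(x-y)\,q_A(Du-A)\dd y\Bigr|&\le cL\int|D\varrho_r(x-y)|\,|u-\ell|\,|Du-A|\dd y\\
 &\le cL\,\beta\,\mathcal E(x)^{1/2}.
\end{align*}
Take $z=Du(y)$ in \eqref{support} and average against $\varrho_r(x-y)$. The linear term vanishes, by the choice of $A$. By Young's inequality,
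\begin{equation}\label{jensen}
 \mathcal E(x)\le\frac2\lambda\bigl[(F(Du))_r(x)-F(Du_r(x))\bigr]+c\,\beta(u;x,r)^2 .
\end{equation}

\emph{Step 3: Minimality.} For $t\le R_0$, compare $u$ with the map that equals $u_r$ on $B(x_0,t)$, equals $u$ outside $B(x_0,t+r)$, and interpolates linearly in the radius between the two. By \eqref{H1},
\[
 \int_{B(x_0,t)}\bigl[F(Du)-F(Du_r)\bigr]\dd x\le C\int_{B(x_0,t+r)\setminus B(x_0,t)}\Psi_r\dd x,
\]
where $\Psi_r=1+|Du|^2+|Du_r|^2+r^{-2}|u-u_r|^2$. The integral of $\Psi_r$ over $B(x_0,2R_0)$ is at most $C$. Integrate in $t$ against the bounded nonnegative weight $-(\eta^2)'(t)$. The result is
\[
 \int\eta^2\bigl[F(Du)-F(Du_r)\bigr]\dd x\le Cr .
\]
Since $\eta$ is Lipschitz, replacing $F(Du)$ by $(F(Du))_r$ changes the left-hand side by at most $Cr$. Combining this with \eqref{jensen}, \eqref{one} and \eqref{two}, we get
\[
 \omega(t)\le c\,\mathbf B(4t)+Ct .
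\]

\emph{Step 4: Decay.} Let $0<\theta<1/4$. Integrate the last inequality with respect to $\mathrm dt/t$ over $(\theta r,r/4)$ and apply \eqref{tail}:
\[
 \omega(\theta r)\log\frac1{4\theta}\le c\,\omega(r)+Cr .
\]
Choose $\theta=\theta(n,N,L/\lambda)$ so that $\omega(\theta r)\le\frac12\omega(r)+Cr$, and define $\sigma\in(0,1/2)$ by $\theta^\sigma=1/2$. Iteration gives $\omega(r)\le Cr^\sigma$. Hence $DU\in W^{s,2}(\R^n)$ for $0<s<\sigma/2$, and Lemma~\ref{frostman} gives the dimension bound.
\end{proof}

\end{document}
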